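\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{pf}{\par\noindent{\em Proof}.}{\hfill$\square$\par\medskip}
\newcommand{\LL}{\mathbb L}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{\bf Finite dimensional motives and\\ the vanishing part of Murre's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
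\maketitle

\section{Introduction}

We work over $\CC$, unless another field of characteristic $0$ is named. Let $\cV$ be the class of connected smooth projective varieties. We write $A^j(X)$ for Chow groups with rational coefficients and $H^*(X)$ for Betti cohomology. The categories of Chow motives and of homological motives are $\mathcal M_{rat}$ and $\mathcal M_{hom}$. The motive $M(X)$ is contravariant in $X$, the Lefschetz motive is $\LL$, and $A^j(M)=Hom(\LL^j,M)$.

An object $M$ of a $\QQ$-linear tensor category is {\it even} if the antisymmetrizer vanishes on some $M^{\otimes n}$, and {\it odd} if the symmetrizer does. We say that $M$ has {\it parity} $w$ if it is even for $w$ even, odd for $w$ odd. A motive is {\it finite dimensional} if it is the sum of an even and an odd motive. Kimura \cite{Ki} and O'Sullivan conjectured that all Chow motives have this property.

By {\it Conjecture C} we mean that the K\"unneth components of the diagonal are algebraic for every $X\in\cV$. A {\it Chow--K\"unneth decomposition} $M(X)=\bigoplus M_i(X)$ is given by orthogonal projectors $\pi_i$ which lift these components and add up to the diagonal. Murre's Conjecture, recalled in Section \ref{murre}, has four parts: (I) such projectors exist; (II) some of them vanish on $A^j(X)$; (III) the filtration they define is canonical; (IV) its first step is homological equivalence.

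Andr\'e and Kahn observed that Murre's Conjecture and the Standard Conjectures together imply finite dimensionality \cite[9.2.4]{AK}. Guletski\u\i\ and Pedrini removed the Standard Conjectures. By \cite[Th.~17]{GP}, $M(X)$ is finite dimensional if $X$ satisfies (I) and $X^m\times X^m$ satisfies Murre's Conjecture, where $m=1+\dim H^*(X)$. The problem is to show that a homologically trivial idempotent is zero. This idempotent lies in a group $A^j(M_{2j})$, about which (II) says nothing, and it is (IV) that kills it. For other relations among the four parts see \cite{J1}, \cite[\S3]{CH} and \cite[\S2]{Vi}.

Our main result, Theorem \ref{main}, shows that (III) and (IV) are superfluous when the hypothesis is made for all varieties. {\it If every $X\in\cV$ satisfies} (I), {\it and the induced projectors of degree $r>2j$ vanish on $A^j(X^m\times X^m)$ for all $m$, then all Chow motives are finite dimensional.} Moreover (III) and the remaining half of (II) follow. Nothing is assumed about the groups $A^j(M_{2j})$. In Theorem \ref{equiv} we weaken the vanishing hypothesis to one which, given Conjecture C, is necessary and sufficient.

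For surfaces with $p_g=0$, finite dimensionality is equivalent to Bloch's Conjecture \cite[Th.~27]{GP}, proofs of which have been announced in \cite{Gu} and \cite{OA}. For $p_g>0$ the problem is open already for K3 surfaces; see \cite{FF} for recent cases. We show that Conjecture C alone implies finite dimensionality for all surfaces not of general type.

Several ideas are borrowed. The computation of cycles on a generic fibre through the total space is Voisin's method \cite{Vo2}. The transport of a cycle along a family is Andr\'e's \cite{An}. Ayoub \cite{Ay2} used nearby cycles to carry Schur finiteness from hypersurfaces to other motives. The passage from $X$ to $X\times X$ in Theorem \ref{equiv} imitates Deligne's use of powers in his proof of the Weil conjectures.

Section \ref{murre} states the hypotheses and draws their first consequences. Section \ref{covers} treats certain double covers by means of a determinant class. Section \ref{vanishing} contains the main theorems, and Section \ref{surfaces} the results on surfaces.

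\section{Murre's Conjecture and weights}
\label{murre}

\begin{conjecture}[Murre \cite{Mu}]
Let $X\in\cV$.

(I) $X$ has a Chow--K\"unneth decomposition $\{\pi_i\}$.

(II) $A^j(M_i(X))=0$ if $i>2j$ or $i<j$.

(III) The subgroups $F^\nu A^j(X)=\bigcap_{2j-\nu<i\le 2j}\ker\pi_i$ are the same for all Chow--K\"unneth decompositions.

(IV) $F^1A^j(X)$ is the group of homologically trivial classes.
\end{conjecture}

We use the following results of \cite{Ki} and \cite{AK} freely. Motives of curves and of abelian varieties are finite dimensional. Finite dimensionality passes to sums, summands, tensor products and duals, and parities behave as expected. If $M$ is finite dimensional, its homologically trivial endomorphisms are nilpotent; if moreover $H^*(M)=H^w(M)$, then $M$ has parity $w$. A morphism $f$ between motives of opposite parities is {\it smash nilpotent}, i.e. $f^{\otimes n}=0$ for some $n$. Algebraically trivial cycles are smash nilpotent too \cite{Voe}, \cite{Vo1}. Smash nilpotent morphisms form a tensor ideal, and a smash nilpotent endomorphism is nilpotent.

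If one is willing to use (III), the exponent in \cite[Th.~17]{GP} can be lowered by an elementary argument.

\begin{proposition}
Let $X\in\cV$ satisfy (I) and let $m=1+\max_i\dim H^i(X)$. If $X^m$ satisfies (III), then $M(X)$ is finite dimensional.
\end{proposition}

\begin{pf}
We may assume $\dim X>0$. Put $b=\dim H^i(X)$, and let $N$ be $\wedge^{b+1}M_i(X)$ for $i$ even, $S^{b+1}M_i(X)$ for $i$ odd. Then $N$ has no cohomology and is a summand of one Chow--K\"unneth component of $X^m$. Moving it to any other component gives a new Chow--K\"unneth decomposition. If $N$ is placed in degree $2j$ then $A^j(N)\cap F^1=0$; otherwise $A^j(N)\subset F^1$. Thus (III) gives $A^*(N)=0$, whence $N=0$ by \cite[Lemma 1]{GG}.
\end{pf}

From now on neither (III) nor (IV) is assumed. Fix Chow--K\"unneth decompositions for a finite family in $\cV$. We say that a motive has {\it weight} $w$ if it is a summand of a finite sum of motives
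$$
M_{i_1}(X_1)\otimes\dots\otimes M_{i_s}(X_s)\otimes\LL^c,\qquad i_1+\dots+i_s+2c=w,
$$
where $c\in\mathbb Z$ and the $X_a$ belong to the family, repetitions being allowed.

\begin{definition}
(a) The decompositions are {\rm separated} if $g\circ f$ is nilpotent for all $f:N\to N'$ and $g:N'\to N$, whenever $N$ and $N'$ have different weights.

(b) Let $X$ have a Chow--K\"unneth decomposition. Give $Y=X^m$ the product decomposition $\{\pi_i\}$, and give $Y\times Y$ the decomposition
$$
\Pi_r=\sum_{a+b=r}\pi^t_{2\dim Y-a}\times\pi_b .
$$
The decomposition of $X$ satisfies {\rm (V)} if, for all $m$ and all $r>2j$, the projector $\Pi_r$ acts as $0$ on $A^j(Y\times Y)$.
\end{definition}

Condition (V) is the first half of (II) for the projectors used in \cite[5.8]{J1} and \cite[Lemma 16]{GP}. It says that $Hom(M_s(Y)\otimes\LL^c,M_b(Y))=0$ for $s+2c<b$. Since $\one$ is a summand of $M_0(X)$, it amounts to
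\begin{equation}
\label{triang}
Hom(N,N')=0\quad\text{if the weight of $N$ is smaller than that of $N'$,}
\end{equation}
for the family consisting of $X$ alone.

\begin{lemma}
\label{VW}
If every variety in $\cV$ has a decomposition satisfying (V), then every finite family has separated decompositions.
\end{lemma}

\begin{pf}
Let $T$ be the product of the members, with a decomposition $\{\pi_i\}$ satisfying (V). The motive of a member $X$ is the image of an idempotent $e$ of $M(T)$. By (\ref{triang}) the algebra $End(M(T))$ is triangular. Hence $\sum\pi_ie\pi_i$ is an idempotent congruent to $e$ modulo a nilpotent ideal, and so conjugate to $e$. This gives a Chow--K\"unneth decomposition of $X$ in which $M_i(X)$ is a summand of $M_i(T)$. By (\ref{triang}), one of $f$ and $g$ in the definition is then zero.
\end{pf}

\begin{lemma}
\label{dimzero}
An even or odd dualizable object $N$ with $\tr(id_N)=0$ is zero.
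\end{lemma}

\begin{pf}
Let $e_n$ be the antisymmetrizer, respectively the symmetrizer, on $N^{\otimes n}$. The partial trace of $e_{n+1}$ over the last factor is $\frac{\tr(id_N)\mp n}{n+1}e_n$. So $e_{n+1}=0$ implies $e_n=0$ for every $n\ge1$.
\end{pf}

We shall need to split morphisms of homological motives. Conjecture C, which follows from (I), is enough for this.

\begin{proposition}
\label{CB}
Assume Conjecture C. Then the Lefschetz Standard Conjecture holds, homological and numerical equivalence coincide, and $\mathcal M_{hom}$ is abelian semisimple.
\end{proposition}

\begin{pf}
Let $X\in\cV$ have dimension $d\ge2$ and let $L$ be ample. By \cite{Kl} and \cite{J2} it suffices to show that $L^{d-w}:H^w(X)\to H^{2d-w}(X)$ has an algebraic inverse for $w<d$. Replacing $L$ by a high multiple, we may assume that it is very ample and that a smooth member $i:Z\to X$ of $|L|$ has nonzero vanishing cohomology.

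Let $w\le d-2$, and let $\mathcal Z\to|L|$ be the universal member. Its geometric generic fibre is defined over a field isomorphic to $\CC$, so its $w$-th K\"unneth projector is algebraic. The $\ell$-adic class of this projector is Galois invariant. By averaging and taking the closure we get a cycle on $\mathcal Z\times_{|L|}\mathcal Z$ which induces the projector on a general fibre.

Off the relative diagonal, $\mathcal Z\times_{|L|}\mathcal Z$ is a projective bundle over $X\times X-\Delta_X$, with hyperplane class coming from $|L|$. So on a general fibre our cycle is $\lambda\Delta_Z+\gamma|_{Z\times Z}$, with $\gamma$ a cycle on $X\times X$. It acts as $\lambda+i^*\gamma i_*$. On vanishing cohomology we read $\lambda=0$. On $H^w(Z)=i^*H^w(X)$ we then get
\begin{equation}
\label{left}
\gamma\circ L=id\quad\text{on }H^w(X).
\end{equation}
Thus $i^*$ on $H^w(X)$, and by transposition $i_*$ on $H^{2d-2-w}(Z)$, have algebraic inverses. As $L^{d-w}=i_*L^{d-1-w}i^*$, induction on $d$ settles the case $w\le d-2$.

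Now let $H=H^{d-1}(X)$. Let $E$ be the algebra of algebraic endomorphisms of $H$, and $I$ the left ideal of those of the form $\gamma'L$ with $\gamma'$ algebraic. Suppose $I\ne E$. Lifting an idempotent from the semisimple quotient of $E$, we find an idempotent $e\ne0$ such that $Ie$ lies in the radical. So $\tr(Ie)=0$. By (\ref{left}) for $X\times X$ and $w=2d-2$, there is an algebraic $\gamma$ with $\gamma(L\otimes1+1\otimes L)=id$ on $H\otimes H$. Hence
$$
\tr(e)^2=\tr(\gamma(Le\otimes e))+\tr(\gamma(e\otimes Le)).
$$
Taking first the partial trace over the factor without $L$, we see that both terms lie in $\tr(Ie)$. This is absurd, so $I=E$.
\end{pf}

Together with nilpotence this gives:

\begin{corollary}
\label{split}
Assume Conjecture C. A morphism of Chow motives is a split injection if it is injective on cohomology and its source is finite dimensional. The dual statement holds for surjections.
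\end{corollary}

\section{Motives of double covers}
\label{covers}

Let $DM(S)$ be the category of constructible \'etale motives over $S$, with its six operations \cite{Ay1}, \cite{CD}. In this section its coefficients are $\bar\QQ$; later they are $\QQ$. For $S$ smooth, $Hom(\one,\one(j)[2j])$ is the Chow group of codimension $j$. Over a field, $M(X)\mapsto R\Gamma(X,\one)$ embeds Chow motives as a full tensor subcategory, $\LL=\one(-1)[-2]$, and $Hom(N,N'[1])=0$ for Chow motives $N$ and $N'$. The Betti realization commutes with the six operations \cite{Ay3}.

A {\it Kummer motive} on a smooth variety is an eigensummand of the direct image of $\one$ under a cyclic \'etale cover. Up to isomorphism it is determined by its restriction to a dense open set. For a unit $f$ and $\alpha\in\QQ/\mathbb Z$, we denote by $[f^\alpha]$ the Kummer motive attached to the function $f^\alpha$, and similarly for products of such functions. Its {\it exponent} along a prime divisor at the boundary is $\alpha\,{\rm ord}(f)\in\QQ/\mathbb Z$. On $\Gm$ we have $R\Gamma_c([z^\alpha])=0$ for $\alpha\ne0$.

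\begin{lemma}
\label{clean}
Let $S$ be smooth, $P\to S$ proper, and $U\subset P$ an open set such that $p:U\to S$ is smooth and quasiprojective of relative dimension $n$. Let $K$ be a Kummer motive on $U$. Assume that $(P,U,K)$ is, \'etale locally on $P$, isomorphic over $S$ to a triple $(P',U',K')$ of the following kind: $P'-U'$ is a finite union of closed sets $T$, each fixed pointwise by an action $a$ of $\Gm$ on $(P',U')$ over $S$, with $a^*K'\simeq[z^\alpha]\boxtimes K'$ for some $\alpha\ne0$.

Then $p_!K\simeq p_*K$, and this object is dualizable with dual $p_!K^{-1}(n)[2n]$. Its closed fibres are Chow motives. Over a dense open subset of $S$ it is a summand of $f_*\one$, with $f$ smooth and projective.
\end{lemma}

\begin{pf}
Let $N\in DM(S)$, and let $j$ denote the open immersion. On a local model put $F=j_*(K'\otimes p^*N)$. Smooth base change gives $a^*F\simeq[z^\alpha]\boxtimes F$. Hence $\one\boxtimes F|_T\simeq[z^\alpha]\boxtimes F|_T$ on $\Gm\times T$. Taking the direct image with compact supports to $T$, we get $F|_T=0$.

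So $j_!(K\otimes p^*N)\simeq j_*(K\otimes p^*N)$ for all $N$. It follows that $p_!K\simeq p_*K$, and that the canonical map
$$
p_*K\otimes N\to p_*(K\otimes p^*N)=\underline{Hom}(p_!K^{-1}(n)[2n],N)
$$
is invertible. This proves dualizability. Taking $N$ supported at a closed point $s$ gives $R\Gamma_c(U_s,K)\simeq R\Gamma(U_s,K)$. This isomorphism factors through the motive of a smooth projective compactification of the cyclic cover of $U_s$, so the fibre is a Chow motive. Over a dense open set, use a relative compactification in the same way.
\end{pf}

The lemma applies if $P\to S$ is smooth and $P-U$ is a relative normal crossing divisor with all exponents nonzero: one scales the local equations of its branches. If moreover the fibres $U_s$ are affine, Artin vanishing shows that the realization of $p_!K$ is a local system in degree $n$.

\begin{lemma}
\label{spec}
Let $S$ be a smooth curve and $0\in S$. Let $N,N'\in DM(S)$ be dualizable, and assume that $N_0^\vee\otimes N'_0$ is a Chow motive. Then every $\varphi:N\to N'$ over $S-0$ extends to $S$, and the fibre $\varphi_0$ does not depend on the extension.
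\end{lemma}

\begin{pf}
Put $E=N^\vee\otimes N'$ and let $i:0\to S$. Then $i^!E=E_0\otimes\LL$. The obstruction to extending $\varphi$ lies in $Hom(\one,E_0\otimes\LL[1])=0$. The fibres of two extensions differ by a map factoring through $i^!E\to i^*E$. This last map is zero because $Hom(\LL,\one)=0$.
\end{pf}

By uniqueness, $\varphi\mapsto\varphi_0$ respects compositions, tensor products, partial traces, and automorphisms of $S$ fixing $0$.

Let now $X\in\cV$ have dimension $d\ge2$ and let $L$ be very ample. Let $h,g\in H^0(L)$ have smooth zero divisors which meet transversally. The variety
$$
\{ha^2=gb^2\}\subset X\times\PP^1
$$
is smooth. It is a double cover of the blow up of $X$ along $\{h=g=0\}$. Let $V(h,g)$ be the anti-invariant part of its motive. The branch locus contributes nothing to it, and neither does $\{h=g=0\}\times\Gm$. Therefore
$$
V(h,g)=R\Gamma_c\big(X-\{hg=0\},[(h/g)^{1/2}]\big).
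$$
Its cohomology lies in degree $d$. We denote its rank by $r$.

We shall find $V(h,g)$ in a degenerate fibre of a large family. Put $n=d+1$. Let $Q$ be the $\PP^1$-bundle which compactifies the total space of $L^{-1}$, and let $X_0$, $X_\infty$ be its two sections. We view sections of $L^j$ as functions on the total space. Put
$$
O=\{h\ne0\}\subset Q-X_\infty,\qquad B=\bigoplus_{j=0}^DH^0(L^j)=H^0(Q,\mathcal O(DX_\infty)).
$$
Then $O$ is affine, $\partial=Q-O$ has normal crossings, and $B$ has no base points. For an odd prime $\ell$ define
$$
U=\{(x,G)\in O\times B\mid G(x)\ne0\},\qquad K=[h^{1/2}G^{1/\ell}],\qquad \cG=p_!K[n],
$$
where $p:U\to B$ is the projection. The exponents of $K$ are $1/2$, $1/\ell$ and $-1/2-D/\ell$, so Lemma \ref{clean} applies over a dense open set $B^\circ\subset B$, which we shrink whenever necessary. The realization of $\cG$ on $B^\circ$ is a local system in degree $0$, of rank
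$$
R=\int_Q\frac{c(\Omega^1_Q(\log\partial))}{1-D[X_\infty]} .
$$
This does not depend on $\ell$. It is a polynomial in $D$ with leading coefficient $L^d>0$. We put $m=r+1$, choose $D\ge2m$ such that $R\ge m$, and then choose $\ell>R$.

\begin{lemma}
\label{perm}
Any endomorphism of $\cG^{\otimes m}$ over $B^\circ$ becomes a linear combination of permutations after shrinking $B^\circ$.
\end{lemma}

\begin{pf}
The $m!$ permutations are linearly independent in the realization, because $R\ge m$. So it suffices to bound by $m!$ the dimension of the space of endomorphisms at the generic point.

Let $\tilde U\to U$ be the cover $v^2=h$, $u^\ell=G$, and let $\tilde U^{2m}$ be its fibre power over $B$. Apply Lemma \ref{clean} to the fibre power of $U$. It identifies our space with an eigenspace for $(\mu_2\times\mu_\ell)^{2m}$ in the group $A^{nm}$ of the generic fibre of $\tilde U^{2m}$. The first $m$ factors act through a faithful character and the last $m$ through its inverse.

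Stratify $\tilde U^{2m}$ by the partition of $\{1,\dots,2m\}$ which records the coincidences among the points $x_i\in O$. The space $O$ embeds in $H^0(L)^\vee$ and $D\ge2m$, so $G\in B$ takes arbitrary values at any $2m$ distinct points. Hence each stratum is an affine bundle over the variety of all $(x_i,v_i,u_i)$ with the given coincidences, such that $v_i^2=h(x_i)$ and $u_i^\ell\ne0$ is constant on each block.

On this variety $\Gm$ acts by scaling all the $u_i$ of one block. Its subgroup $\mu_\ell$ therefore acts trivially on the Chow groups of the stratum. Since $\ell>m$, a stratum contributes to our eigenspace only if every block has as many indices $\le m$ as indices $>m$.

Such a partition has $c\le m$ blocks, and the generic fibre of the stratum has dimension $nc$. Our cycles have dimension $nm$, so $c=m$. There are $m!$ such strata. The components of each are permuted transitively by the group, so each contributes at most one dimension.
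\end{pf}

\begin{lemma}
\label{det}
Assume Conjecture C. After shrinking $B^\circ$, there are a Chow motive $N$ over $\CC$, a Kummer motive $\mathcal A$ on $B^\circ$, and an endomorphism $\epsilon$ of $\wedge^R\cG$ with nonzero trace which factors through $N\otimes\mathcal A[nR]$.
\end{lemma}

\begin{pf}
The realization of $\wedge^R\cG$ has rank one. Its local monodromies are roots of unity by the monodromy theorem, and they generate the monodromy group since $B$ is an affine space. So it is the realization of a Kummer motive $\mathcal A$.

The object $\mathcal E=\wedge^R\cG\otimes\mathcal A^{-1}[-nR]$ has constant realization, and is a summand of $f_*\one$ for a smooth projective $f:T\to B^\circ$. Let $\bar T$ be a smooth projective compactification of $T$. Restriction gives a morphism $\rho$ from the constant motive $M(\bar T)$ to $\mathcal E$. Fix $b\in B^\circ$ and put $N=\mathcal E_b$. By the theorem of the fixed part \cite[4.1.1]{De}, $\rho_b$ is surjective on cohomology. By Proposition \ref{CB} it has a section modulo homological equivalence. Composing this section with $\rho$, we get $N\to\mathcal E$, invertible in the realization.

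The same argument for $\mathcal E^\vee$ gives $\mathcal E\to N$, invertible in the realization. The composite $\mathcal E\to N\to\mathcal E$ yields $\epsilon$.
\end{pf}

\begin{theorem}
\label{double}
Assume Conjecture C. Then $V(h,g)$ has parity $d$. The same holds over any field of characteristic $0$.
\end{theorem}

\begin{pf}
The assertion is the vanishing of a cycle. Rational Chow groups inject under field extensions, and the data are defined over a subfield which embeds in $\CC$. So we may work over $\CC$. By specialization \cite[20.3]{Fu}, it suffices to prove $\wedge^m(V(h,g)[d])=0$ for general $g$.

View $\epsilon$ as an endomorphism of $\cG^{\otimes R}$, and let ${\rm Tr}(\epsilon)$ be its partial trace over the last $R-m$ factors. This is unchanged by composition with the antisymmetrizer $e_m$. By Lemma \ref{perm},
\begin{equation}
\label{key}
{\rm Tr}(\epsilon)=c\,e_m\quad\text{on }\cG^{\otimes m}.
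\end{equation}
Here $c\ne0$, because $\tr(\epsilon)\ne0$.

We specialize (\ref{key}) along the line $G=t+g_1+\dots+g_D$, where $g_j\in H^0(L^j)$ are general and $g=g_1$. Blow up $X_0\times0$ in $Q\times\Af^1$. The fibre at $t=0$ consists of two copies of $Q$ meeting along a copy of $X$. We call the exceptional one {\it inner} and the other {\it outer}.

Let $y$ be a local fibre coordinate on $L^{-1}$, and write $h=y\bar h$, $g_j=y^j\bar g_j$. Near the double locus we have $t=yw$ and
$$
h=y\,x_1,\quad G=y\,x_2,\qquad x_1=\bar h,\quad x_2=w+\bar g_1+y\bar g_2+\cdots .
$$
At a point of the double locus, $y$, $w$ and those $x_i$ which vanish there are part of a coordinate system. Elsewhere on the special fibre the horizontal boundary has relative normal crossings. On the outer component this follows from Bertini's theorem. On the inner component, with fibre coordinate $y/t$, it holds because $G/t$ restricts to $1+g_1$.

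Make the base change $t=s^{2\ell}$. Let $S$ be a small $\mu_{2\ell}$-stable neighbourhood of $0$ in the $s$-line, such that $S-0$ maps to $B^\circ$. Let $U_S$ be the complement of the horizontal boundary and of the double locus. It is smooth over $S$, with special fibre $U_{in}\sqcup U_{out}$. The cover $\tilde U$ extends to an \'etale cover of $U_S$: along $U_{out}$ use $v$ and $u$, and along $U_{in}$ use $v/s^\ell$ and $u/s^2$. So $K$ extends to $U_S$.

Lemma \ref{clean} applies to this family. At the double locus the model is $\{yw=s^{2\ell}\}\times\Af^d$, with the extension of $[y^{1/2+1/\ell}x_1^{1/2}x_2^{1/\ell}]$, where we omit any $x_i$ which is a unit. The required actions are the scalings of the $x_i$ and $(y,w)\mapsto(zy,z^{-1}w)$. Thus $\cG$ extends to a dualizable object on $S$, with fibre
$$
\cG_0=V_{in}\oplus V_{out},
$$
and $\cG_0[-n]$ is a Chow motive.

We have $U_{in}=\{x\in O\mid 1+g(x)\ne0\}$, with the Kummer motive $[h^{1/2}(1+g)^{1/\ell}]$. The locus $g=0$ is a product with $\Gm$ and contributes nothing. On its complement, take $z=g$ as fibre coordinate. This gives
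$$
V_{in}=V(h,g)[d]\otimes J,\qquad J=R\Gamma_c\big(\Af^1-\{0,-1\},[z^{1/2}(1+z)^{1/\ell}]\big)[1].
$$
By the proof of Lemma \ref{clean}, $J[-1]$ is a summand of the motive of a curve. Its cohomology has rank one and lies in degree $1$, so $J$ is even of dimension $1$. In particular the realizations of $V_{in}$ and $V_{out}$ have ranks $r$ and $R-r$.

Let $\zeta$ generate $\mu_{2\ell}$, and consider $\sigma:(s,v,u)\mapsto(\zeta s,v,u)$. It acts trivially on the cover of $U_{out}$. On the cover of $U_{in}$ it acts as the generator $(-1,\zeta^{-2})$ of the deck group. Hence $\sigma$ is the identity on $V_{out}$, and is multiplication by a primitive $2\ell$-th root of unity $\xi$ on $V_{in}$. Write
$$
\cG_0^{\otimes R}=E_0\oplus\dots\oplus E_R,
$$
where $E_a$ is the sum of the products with exactly $a$ factors $V_{in}$. Then $\sigma=\xi^a$ on $E_a$. These scalars are distinct, since $\ell>R$.

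The pull back of $\mathcal A$ is unramified at $s=0$, because the realization of $\cG$ is. By Lemma \ref{spec}, the endomorphism $\epsilon$ and its factorization specialize. They come from the $t$-line, so their specializations commute with $\sigma$. But $\sigma$ acts on $N\otimes\mathcal A_0$ by a scalar. Hence $\epsilon_0$ is an endomorphism of a single $E_a$, extended by zero. It factors through $\wedge^aV_{in}\otimes\wedge^{R-a}V_{out}$ and has nonzero trace, so this object has nonzero realization. This forces $a=r$.

Since $m>r$, it follows that $\epsilon_0$ vanishes on $V_{in}^{\otimes m}\otimes\cG_0^{\otimes(R-m)}$. By the specialization of (\ref{key}), $e_m=0$ on $V_{in}^{\otimes m}$. Finally, $J$ is even of dimension $1$, so it is invertible and permutations act trivially on its powers. Therefore $\wedge^m(V(h,g)[d])=0$.
\end{pf}

\section{Finite dimensional motives and\\ the vanishing conjecture}
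\label{vanishing}

We need two functors over a field $k$ of characteristic $0$. The first is the weight complex $\omega:DM(k)\to K^b(\mathcal M_{rat})$. It is exact and symmetric monoidal, and is the identity on Chow motives \cite{Bo}, \cite[Cor.~4.5]{Ao}.

The second is Ayoub's functor of nearby cycles $\Psi$, see \cite[Ch.~3]{Ay1} and \cite{Ay2}. Let $\mathcal Y$ be quasiprojective over the local ring of $\Af^1_k$ at $0$, with fibres $Y_\eta$ and $Y_0$. Then $\Psi:DM(Y_\eta)\to DM(Y_0)$ is exact and has the following properties.

1) There is a natural map $F|_{Y_0}\to\Psi(F|_{Y_\eta})$ for $F\in DM(\mathcal Y)$. Both $\Psi$ and this map commute with projective direct images. For $F=\one$ the map is invertible where the family is smooth.

2) The functor $\Psi:DM(k(t))\to DM(k)$ is symmetric monoidal.

3) Suppose that $\mathcal Y$ is semistable, and that $Y_0=Y_1\cup Y_2$ with $Y_1$, $Y_2$ smooth. Let $j:Y_1-Y_2\to Y_1$. Then the restriction of $\one\to\Psi\one$ to $Y_1$ is the adjunction map $\one\to j_*\one$.

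Let $X$ be smooth, projective and geometrically connected over $k$, of dimension $d\ge2$. Let $g,g'$ be sections of a very ample line bundle such that $Z=\{g=0\}$ and $W=\{g=g'=0\}$ are smooth of codimensions $1$ and $2$. Let $\tilde X$ be the blow up along $W$. We view $Z$ also as a fibre of $\tilde X\to\PP^1$.

\begin{proposition}
\label{three}
Assume Conjecture C. There is $\mathcal N\in DM(k)$ of parity $d$ such that:

(i) the canonical map $R\Gamma_c(X-Z)\to R\Gamma(X-Z)$ factors through $\mathcal N$;

(ii) $\omega(\mathcal N)$ is the complex
\begin{equation}
\label{complex}
M(Z)\otimes\LL\longrightarrow M(\tilde X)\longrightarrow M(Z)
\end{equation}
in degrees $-1,0,1$, formed by the Gysin map and the restriction.
\end{proposition}

\begin{pf}
Let $\mathcal Y$ be the family of double covers $u^2=g^2-tg'^2$ of $\tilde X$. It is semistable at $t=0$, and $Y_0$ consists of two copies $Y_1$, $Y_2$ of $\tilde X$ meeting along $Z$. Over an algebraic closure of $k(t)$, the anti-invariant part $M(Y_\eta)^-$ becomes $V(g-\sqrt tg',g+\sqrt tg')$. By Theorem \ref{double} and 2), $\mathcal N=\Psi M(Y_\eta)^-$ has parity $d$.

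The cone of $\one\to\Psi\one$ on $Y_0$ is supported on $Z$, so restriction to $Y_1$ does not change it. Take global sections of the resulting morphism of triangles. By 1), the map $R\Gamma(Y_0)\to\Psi M(Y_\eta)$ is the sum of the identity of $M(\tilde X)$ and a map $R\Gamma_c(\tilde X-Z)\to\mathcal N$. Removing the first summand and using 3), we obtain a morphism of distinguished triangles
$$
\begin{array}{ccccc}
M(Z)\otimes\LL&\to&R\Gamma_c(\tilde X-Z)&\to&\mathcal N\\
\|&&\downarrow&&\downarrow\\
M(Z)\otimes\LL&\to&M(\tilde X)&\to&R\Gamma(\tilde X-Z).
\end{array}
$$
The lower one is the Gysin triangle, and the middle arrow is the canonical one. This proves (i), as $X-Z$ is open in $\tilde X-Z$. It also proves (ii), as the weight complex of $R\Gamma_c(\tilde X-Z)$ is $M(\tilde X)\to M(Z)$.
\end{pf}

We return to $k=\CC$ and fix a finite family with separated decompositions. Let $\cC$ be the category of summands of finite sums of motives having a weight. It is a rigid tensor category. Let $\mathcal I$ be the ideal generated by the morphisms between motives of different weights. It is a tensor ideal, because weights add.

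If $f$ is one of these generators, then $1-gf$ is invertible for all $g$, by separatedness. So $\mathcal I$ lies in the radical of $\cC$ \cite[\S1.4]{AK}. Let $\bar\cC$ be the pseudoabelian hull of $\cC/\mathcal I$. Then the functor $\cC\to\bar\cC$, $M\mapsto\bar M$, reflects split injections and kills no nonzero idempotent. In particular it reflects parity.

In $\bar\cC$ there are no nonzero morphisms between different weights. So every object, and every complex, is canonically the sum of its parts of weight $w$. Duality changes the sign of the weight.

By a {\it flag} in $X$ we mean a chain $X\supset Z\supset W\supset\cdots$ of successive smooth hyperplane sections, ending in dimension $0$.

\begin{lemma}
\label{wl}
Assume Conjecture C. Let $X\in\cV$ have dimension $d$, and suppose that the motives of all members of a flag $X\supset Z\supset\cdots$ lie in $\cC$. Then the restriction $\bar M_w(X)\to\bar M_w(Z)$ is an isomorphism for $w\le d-2$.
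\end{lemma}

\begin{pf}
For $d\le1$ both sides vanish. Let $d\ge2$. By the blow up formula, the part of weight $w$ of (\ref{complex}) is
$$
C_w:\quad\bar M_{w-2}(Z)\otimes\LL\to\bar M_w(X)\oplus\big(\bar M_{w-2}(W)\otimes\LL\big)\to\bar M_w(Z).
$$
It has parity $d$ in $K^b(\bar\cC)$. The second component of the first map is, up to sign, the restriction from $Z$ to $W$. It is invertible by induction. So $C_w$ is homotopy equivalent to $\bar M_w(X)\to\bar M_w(Z)$. By the weak Lefschetz theorem, the trace of the identity of this complex is zero. Lemma \ref{dimzero} shows that it is contractible.
\end{pf}

\begin{theorem}
\label{equiv}
The following are equivalent:

(a) Conjecture C holds and all Chow motives are finite dimensional;

(b) every finite family in $\cV$ has separated Chow--K\"unneth decompositions.
\end{theorem}

\begin{pf}
Assume (a). Chow--K\"unneth decompositions exist by \cite[Cor.~9]{GP}. They are separated, because morphisms between different weights are homologically trivial.

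Assume (b). Then Conjecture C holds. We prove that $M(X)$ is finite dimensional by induction on $d=\dim X$, and may assume $d\ge2$.

Choose a flag $X\supset Z\supset W\supset\cdots$, with $Z=\{g=0\}$ and $g\in H^0(L)$. On $Y=X\times X$ choose a section $g''$ of $L\boxtimes L$ with smooth zero divisor. These data are defined over a countable algebraically closed field $k_0\subset\CC$. For $\tau\in\CC-k_0$, the divisor
$$
Z'_\tau=\{g\boxtimes g=\tau g''\}\subset Y
$$
is smooth. Complete it to a flag in $Y$. Apply (b) to the family formed by $X$ and the components of the proper members of both flags. Give $Y$ the product decomposition. We shall show that $\bar M_w(X)$ has parity $w$ for every $w$, which suffices. By induction $M_w(Z)$ has parity $w$, so Lemma \ref{wl} settles the case $w\le d-2$.

{\it The case $w=d-1$.} Put $\pi=\pi_{d-1}$ and $N=M_{d-1}(X)$. The summand $N\otimes N$ of $M(Y)$ has weight $\dim Y-2$. By Lemma \ref{wl}, the restriction $N\otimes N\to M(Z'_\tau)$ is a split injection in $\bar\cC$, hence in $\cC$. So there is a correspondence $\Gamma$ supported on $Z'_\tau\times Y$ such that
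\begin{equation}
\label{rel}
\pi\circ\pi=\pi,\qquad\Gamma\circ(\pi\otimes\pi)=\pi\otimes\pi .
\end{equation}

We let $\tau$ tend to $0$. The cycles and the relations (\ref{rel}) are defined over a finitely generated extension of $k_0(\tau)$. Write it as the function field of a smooth $k_0$-variety $T$ on which $\tau$ defines a proper surjection to $\Af^1$. Take the closures of the cycles over $T$, and restrict them to the fibre at a $k_0$-point where $\tau=0$. By specialization, the resulting classes $\pi'$ and $\Gamma'$ still satisfy (\ref{rel}). Moreover $\Gamma'$ is supported on $(Z\times X\cup X\times Z)\times Y$.

The projectors $\pi$ and $\pi'$ are algebraically equivalent. They are therefore congruent modulo a nil ideal, and $(X,\pi')\simeq N$. Let $u:\bar N\to\bar M_{d-1}(Z)$ be induced by the restriction of $(X,\pi')$ to $Z$. The condition on the support of $\Gamma'$ gives morphisms $\gamma_1$, $\gamma_2$ with
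\begin{equation}
\label{two}
id_{\bar N\otimes\bar N}=\gamma_1\circ(u\otimes1)+\gamma_2\circ(1\otimes u).
\end{equation}

For $I\subset\{1,\dots,n\}$, let $u_I$ be the morphism on $\bar N^{\otimes n}$ which applies $u$ to the factors in $I$. If $a\ne b$ lie outside $I$, then (\ref{two}) expresses $u_I$ as a sum of morphisms factoring through $u_{I\cup a}$ and $u_{I\cup b}$. Starting from $I=\emptyset$, we get
$$
id_{\bar N^{\otimes n}}=\sum_{|I|=n-1}\gamma_I\circ u_I .
$$
Let $e_n$ be the antisymmetrizer if $d-1$ is even, and the symmetrizer otherwise. Choose $n$ such that $e_{n-1}=0$ on $M_{d-1}(Z)^{\otimes(n-1)}$. Then $u_I\circ e_n=0$ whenever $|I|=n-1$. So $e_n=0$ on $\bar N^{\otimes n}$, as required.

{\it The case $w>d$.} Here $\bar M_w(X)\simeq\bar M_{2d-w}(X)^\vee\otimes\LL^d$, and the previous cases apply.

{\it The case $w=d$.} The complex $C_d$ from the proof of Lemma \ref{wl} has parity $d$. The restriction $H^{d-2}(Z)\to H^{d-2}(W)$ is injective, and $H^d(X)\to H^d(Z)$ is surjective, by the Lefschetz theorems. By Corollary \ref{split}, the first map of $C_d$ is a split injection and the second a split surjection. So the middle term is the sum of the two outer terms and of an object isomorphic to $C_d$ in $K^b(\bar\cC)$. All three have parity $d$. Hence so does the summand $\bar M_d(X)$.
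\end{pf}

\begin{theorem}
\label{main}
Suppose that every $X\in\cV$ has a Chow--K\"unneth decomposition satisfying (V). Then, for every $X\in\cV$:

(i) the motive $M(X)$ is finite dimensional;

(ii) every numerically trivial endomorphism of $M(X)$ is nilpotent;

(iii) every Chow--K\"unneth decomposition of $X$ satisfies all of (II);

(iv) $X$ satisfies (III).
\end{theorem}

\begin{pf}
Part (i) follows from Lemma \ref{VW} and Theorem \ref{equiv}. Part (ii) follows from (i) and Proposition \ref{CB}.

Let $\{\pi_i\}$ satisfy (V). Then $A^j(M_i(X))=0$ for $i>2j$, by (\ref{triang}). Let $i<j\le\dim X$, and let $T$ be a smooth linear section of $X$ of dimension $i$. By Corollary \ref{split}, $M_i(X)$ is a summand of $M(T)$. Hence $A^j(M_i(X))=0$, and (II) holds for $\{\pi_i\}$.

Let $\{\pi'_i\}$ be another decomposition. The correspondence $\phi=\sum\pi'_i\pi_i$ is the identity on cohomology, hence invertible, and $\pi'_i=\phi\pi_i\phi^{-1}$. This proves (iii). It also shows that the filtration defined by $\{\pi'_i\}$ is $\phi(F^\bullet)$. Now
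$$
F^\nu A^j(X)=A^j\Big(\bigoplus_{i\le2j-\nu}M_i(X)\Big),
$$
and by (\ref{triang}) this subgroup is stable under $\phi$ and $\phi^{-1}$. This proves (iv).
\end{pf}

\begin{remark}
(What is not proved) {\rm Like \cite[Th.~17]{GP}, Theorem \ref{main} is an implication between open conjectures. Unlike that theorem, it needs its hypothesis for auxiliary varieties, and not only for the powers of $X$. We do not obtain (IV). Nor do we know whether (I) alone implies finite dimensionality. By Theorem \ref{equiv}, this is exactly the question whether the decompositions can be chosen separated.}
\end{remark}

\section{Surfaces}
\label{surfaces}

For a surface the vanishing hypothesis can be replaced by a condition on a single $1$-cycle, on the product of the surface and a curve.

\begin{theorem}
\label{surf}
Assume Conjecture C. Let $X\in\cV$ be a surface, $Z_0$ an effective ample divisor, and $\nu:\tilde Z_0\to X$ the normalization of its support. Then $M(X)$ is finite dimensional if and only if there is a decomposition $M(X)=N\oplus N'$, given by symmetric projectors, such that $N'$ is finite dimensional and $\nu^*:N\to M(\tilde Z_0)$ is smash nilpotent.
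\end{theorem}

\begin{pf}
If $M(X)$ is finite dimensional, let $N$ be the transcendental motive $t_2(X)$ of \cite{KMP}. The component of $\nu^*$ in $M_1(\tilde Z_0)$ joins motives of opposite parities. The other components are homologically trivial cycles on a surface, hence algebraically trivial. So $\nu^*$ is smash nilpotent on $N$.

Conversely, consider a pencil spanned by a very ample multiple of $Z_0$, at $s=0$, and by a smooth curve. Let $Z$ be its generic member, over $k=\CC(s)$. Let $\mathcal M'$ be the quotient of $\mathcal M_{rat}$ by the smash nilpotent morphisms. The composite
$$
\Theta:DM(k)\stackrel{\Psi}{\longrightarrow}DM(\CC)\stackrel{\omega}{\longrightarrow}K^b(\mathcal M_{rat})\longrightarrow K^b(\mathcal M')
$$
is an exact tensor functor, and $\Theta(N_k)=N$.

By property 1), the restriction $M(X)\to\Psi M(Z)$ factors through $R\Gamma(Z_0)$. Let $\Sigma$ be the singular set of the support of $Z_0$. The weight complex of $R\Gamma(Z_0)$ is
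$$
M(\tilde Z_0)\oplus M(\Sigma)\to M(\nu^{-1}\Sigma),
$$
in degrees $0$ and $1$, and restriction to $\Sigma$ factors through $\nu^*$. So $\Theta$ kills $N_k\to M(Z)$. By duality it also kills the Gysin map $M(Z)\otimes\LL\to N_k$.

Hence the inclusion $N\to M(X)$ lifts to $\Theta R\Gamma_c(X_k-Z)$, and the projection $M(X)\to N$ extends to $\Theta R\Gamma(X_k-Z)$. By Proposition \ref{three}(i), $N$ is a retract of the even object $\Theta\mathcal N$. So the antisymmetrizer on some $N^{\otimes n}$ is smash nilpotent. Being idempotent, it is zero.
\end{pf}

\begin{corollary}
Assume Conjecture C. Then every smooth projective surface which is not of general type has a finite dimensional motive. In particular this holds for every projective K3 surface.
\end{corollary}

\begin{pf}
Finite dimensionality passes from a surface to any surface which it dominates rationally. It holds for products of curves and for abelian surfaces. By the classification of surfaces, it remains to treat K3 surfaces and elliptic surfaces $f:X\to C$. In the second case we may assume, after a base change, that $f$ is relatively minimal and has a section $\sigma$. If $f$ is smooth, it is isotrivial and $X$ is dominated by a product of curves. So we may also assume that there is a singular fibre.

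A K3 surface has an ample divisor $Z_0$ whose components are all rational \cite{MM}. Take $N=t_2(X)$. The maps $N\to M(\PP^1)=\one\oplus\LL$ are given by homologically trivial cycles on $X$, so they are smash nilpotent. Theorem \ref{surf} applies.

In the elliptic case, the union of the section and the singular fibres has affine complement. So it supports an ample divisor $Z_0$ \cite{Go}. Let $c$ be the number of fibre components which miss the section. Their classes, together with $f^*$ and $\sigma_*$, define
$$
\varphi:N'=M(C)\oplus(M(C)\otimes\LL)\oplus\LL^{\oplus c}\longrightarrow M(X).
$$
The intersection form pulls back to a nondegenerate form on $H^*(N')$. So $\varphi^t\varphi$ is invertible by Corollary \ref{split}, and $M(X)=N\oplus N'$ with $N=\ker\varphi^t$. The projectors are symmetric. The map $\sigma^*$ vanishes on $N$, being a component of $\varphi^t$. The other components of $Z_0$ are rational, and restriction to them vanishes on $H^*(N)$. As before these restrictions are smash nilpotent on $N$, and Theorem \ref{surf} applies.
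\end{pf}

\begin{small}
\begin{thebibliography}{KMP}

\bibitem[An]{An} Y. Andr\'e, Pour une th\'eorie inconditionnelle des motifs, Publ. Math. IH\'ES 83 (1996).

\bibitem[AK]{AK} Y. Andr\'e, B. Kahn, Nilpotence, radicaux et structures mono\"\i dales (with an appendix by P. O'Sullivan), Rend. Sem. Mat. Univ. Padova 108 (2002).

\bibitem[Ao]{Ao} K. Aoki, The weight complex functor is symmetric monoidal, Adv. Math. 368 (2020).

\bibitem[Ay1]{Ay1} J. Ayoub, Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique I, II, Ast\'erisque 314, 315 (2007).

\bibitem[Ay2]{Ay2} J. Ayoub, The motivic vanishing cycles and the conservation conjecture, in Algebraic cycles and motives, Vol. 1, LMS Lecture Notes 343 (2007).

\bibitem[Ay3]{Ay3} J. Ayoub, Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti, J. Inst. Math. Jussieu 9 (2010).

\bibitem[Bo]{Bo} M. Bondarko, Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general), J. K-Theory 6 (2010).

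\bibitem[CD]{CD} D.-C. Cisinski, F. D\'eglise, Triangulated categories of mixed motives, Springer, 2019.

\bibitem[CH]{CH} A. Corti, M. Hanamura, Motivic decomposition and intersection Chow groups I, Duke Math. J. 103 (2000).

\bibitem[De]{De} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971).

\bibitem[FF]{FF} S. Floccari, L. Fu, The hyper-Kummer construction, arXiv:2607.07528.

\bibitem[Fu]{Fu} W. Fulton, Intersection theory, Springer, 1984.

\bibitem[Go]{Go} J. E. Goodman, Affine open subsets of algebraic varieties and ample divisors, Ann. of Math. 89 (1969).

\bibitem[GG]{GG} S. Gorchinskiy, V. Guletski\u\i, Motives and representability of algebraic cycles on threefolds over a field, J. Algebraic Geom. 21 (2012).

\bibitem[Gu]{Gu} V. Guletski\u\i, The Bloch conjecture, arXiv:2512.12451.

\bibitem[GP]{GP} V. Guletski\u\i, C. Pedrini, Finite dimensional motives and the Conjectures of Beilinson and Murre, K-Theory 30 (2003); arXiv:math/0303170.

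\bibitem[J1]{J1} U. Jannsen, Motivic sheaves and filtrations on Chow groups, in Motives, Proc. Sympos. Pure Math. 55, Part 1 (1994).

\bibitem[J2]{J2} U. Jannsen, Motives, numerical equivalence, and semi-simplicity, Invent. Math. 107 (1992).

\bibitem[KMP]{KMP} B. Kahn, J. P. Murre, C. Pedrini, On the transcendental part of the motive of a surface, in Algebraic cycles and motives, Vol. 2, LMS Lecture Notes 344 (2007).

\bibitem[Ki]{Ki} S.-I. Kimura, Chow groups are finite dimensional, in some sense, Math. Ann. 331 (2005).

\bibitem[Kl]{Kl} S. Kleiman, The standard conjectures, in Motives, Proc. Sympos. Pure Math. 55, Part 1 (1994).

\bibitem[MM]{MM} S. Mori, S. Mukai, The uniruledness of the moduli space of curves of genus 11, Lecture Notes in Math. 1016 (1983).

\bibitem[Mu]{Mu} J. P. Murre, On a conjectural filtration on the Chow groups of an algebraic variety I, Indag. Math. 4 (1993).

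\bibitem[OA]{OA} OpenAI, Bloch's conjecture for surfaces with $p_g=0$, preprint, September 2026, {\tt github.com/openai/math}.

\bibitem[Vi]{Vi} C. Vial, Remarks on motives of abelian type, Tohoku Math. J. 69 (2017).

\bibitem[Voe]{Voe} V. Voevodsky, A nilpotence theorem for cycles algebraically equivalent to zero, Internat. Math. Res. Notices (1995).

\bibitem[Vo1]{Vo1} C. Voisin, Remarks on zero-cycles of self-products of varieties, in Moduli of vector bundles, Lecture Notes in Pure and Appl. Math. 179 (1996).

\bibitem[Vo2]{Vo2} C. Voisin, The generalized Hodge and Bloch conjectures are equivalent for general complete intersections, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\end{thebibliography}
\end{small}

\end{document}
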